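\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ha}{\mathbb H}
\newcommand{\V}{\mathbf V}
\newcommand{\K}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\En}{\mathcal E}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm O}
\newcommand{\Gtwosplit}{\mathsf G_2'}
\newcommand{\Osc}{\mathsf{Osc}}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline\partial}
\newcommand{\hM}{\widehat M}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{mainthm}{Theorem}
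\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\title[Harmonic maps to pseudo-hyperbolic spaces]{Harmonic Maps to Pseudo-Hyperbolic Spaces and Alternating Surfaces in All Ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an existence and uniqueness theorem for equivariant harmonic maps into the pseudo-hyperbolic space $\Ha^{k,l}$, in every signature. It holds for all convex cocompact representations and for closed Riemannian domains of any dimension. As a consequence, every $P_1$-Anosov representation of a closed surface group into $\Or(p,q)$ admits an equivariant weakly conformal harmonic map to a pseudo-hyperbolic space.

For $\Theta$-positive representations into $\SO(p,q)$, and for Hitchin representations into $\SO(p,p-1)$, $\SO(p,p)$ and $\Gtwosplit$, we show that the harmonic maps are spacelike embeddings with Frenet frames of alternating signature. Hence every such representation preserves an alternating minimal surface, whose area obeys a sharp lower bound. Surfaces of this kind were previously available in rank two and for cyclic Higgs bundles.
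\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $S$ is a closed oriented surface with Euler characteristic $\chi<0$. In rank two, much of the geometry of a Hitchin or maximal representation of $\pi_1S$ is carried by one auxiliary equivariant surface. For $\mathrm{SL}(3,\R)$ it is a hyperbolic affine sphere \cite{Lof01,Lab07}. For $\SO_0(2,n+1)$ it is a maximal spacelike surface in $\Ha^{2,n}$ \cite{CTT19}. For $\Gtwosplit$ it is an alternating $J$-holomorphic curve in the pseudosphere $\hat{\mathbb S}^{2,4}$, which is $\Ha^{4,2}$ with the sign of the metric reversed \cite{Bar10,Lab17,CT23}. Davalo and Evans \cite{DE25} showed that the analytic constructions of geometric structures for these groups all start from the Frenet frame of such a surface, and asked which other groups admit a similar picture.

In higher rank, the first obstacle is that the surface is missing. Cyclic Higgs bundles do produce harmonic maps to pseudo-Riemannian symmetric spaces in all ranks \cite{Nie24,RT25,LZ26,BDL26}, but they reach few representations. For instance, the cyclic Hitchin representations in $\SO(p,p-1)$, $p\ge3$, depend on $(4p-2)|\chi|$ real parameters, while the Hitchin component has dimension $(p-1)(2p-1)|\chi|$. Direct existence theorems in $\Ha^{k,l}$ are known for spacelike submanifolds of the top dimension $k$, whose normal bundle is definite \cite{CTT19,LTW24,SST23}. For a spacelike surface with $k\ge3$ and $l\ge1$, the normal bundle is indefinite, so the area functional has infinite index and infinite coindex.

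\subsubsection*{Our focus}
We remove this obstacle for the orthogonal groups. We first prove an analogue for $\Ha^{k,l}$ of the theorem of Donaldson and Corlette on equivariant harmonic maps \cite{Don87,Cor88}. We then attach an alternating minimal surface to \emph{every} $\Theta$-positive representation into $\SO(p,q)$, whether or not it comes from a cyclic Higgs bundle.

\subsubsection*{Strategy}
A map $\sigma$ to the quadric $\Ha^{k,l}$ is harmonic exactly when it solves a linear equation $\Delta\sigma=P\sigma$ for some scalar potential $P$. We do not try to control the second variation of the energy. We use instead that $\sigma$ pairs positively with each point $t$ of the limit set. This gives a family of positive solutions $u_t$ of a single Schr\"odinger equation, and all our estimates come from the maximum principle for this family.

\subsection{Main Results}

\subsubsection{Harmonic maps}
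Let $\langle\cdot,\cdot\rangle$ be the standard form on $\R^{k,l+1}$ and write
\[\Ha^{k,l}=\{v\in\R^{k,l+1}\mid\langle v,v\rangle=-1\}.\]
We consider representations $\rho:\Gamma\to\Or(k,l+1)$ of non-elementary hyperbolic groups that are \emph{convex cocompact}, following Danciger, Gu\'eritaud and Kassel \cite{DGK18}; see Definition \ref{def:cc}. The limit map of such a representation lifts to a map $\xi$ from $\del\Gamma$ to the null vectors, and $\rho$ preserves the open set
\[\Omega_\rho=\{v\in\Ha^{k,l}\mid\langle v,\xi(t)\rangle<0\text{ for all }t\in\del\Gamma\}.\]

\begin{mainthm}[Equivariant Harmonic Maps]\label{thmA}
Let $M$ be a closed connected Riemannian manifold and $\hM\to M$ a connected normal cover with deck group $\Gamma$. Let $\rho:\Gamma\to\Or(k,l+1)$ be convex cocompact. Then there is a unique $\rho$-equivariant harmonic map $\sigma:\hM\to\Omega_\rho$.

The map $\sigma$ is proper and takes values in the convex hull of the limit set. It depends smoothly on the metric of $M$, and varies continuously in $C^\infty_{\mathrm{loc}}$ along paths of convex cocompact representations.
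\end{mainthm}

For $l=0$, the set $\Omega_\rho$ is real hyperbolic space and the theorem is classical. For $l\geq1$, uniqueness needs a restriction on the image: a Fuchsian group acting on $\Ha^{2,1}$ also admits constant equivariant maps.

Now take $M=S$ and $\Gamma=\pi_1S$. The energy $\frac12\int_S\langle d\sigma,d\sigma\rangle\,dA$ defines a function $\En_\rho$ on Teichm\"uller space $T(S)$.

\begin{mainthm}[Conformal Harmonic Maps]\label{thmB}
Let $\rho:\pi_1S\to\Or(k,l+1)$ be convex cocompact. Then $\En_\rho$ is smooth, non-negative and proper. At each of its critical points, and in particular at a minimum, $\sigma$ is weakly conformal.
\end{mainthm}

Here \emph{weakly conformal} means that the trace-free part of $\sigma^*\langle\cdot,\cdot\rangle$ vanishes. Since $\del\pi_1S$ is connected, every $P_1$-Anosov representation $\pi_1S\to\Or(p,q)$ is convex cocompact, up to changing the sign of the form and multiplying by a character with values in $\{\pm1\}$ \cite{DGK18}. Thus Theorem \ref{thmB} applies to all of them, and in particular to all $P_\beta$-Anosov representations into $\Gtwosplit<\SO(3,4)$, where $\beta$ is the short root.

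\subsubsection{Alternating surfaces}
Let $p\ge2$ and $q\ge p-1$. We call $\rho:\pi_1S\to\SO(p,q)$ \emph{positive} in each of the following cases:
\begin{itemize}
\item $q\in\{p-1,p\}$ and $\rho$ is Hitchin;
\item $q>p=2$ and $\rho$ is a maximal representation into $\SO_0(2,q)$;
\item $q>p>2$ and $\rho$ is $\Theta$-positive in the sense of Guichard and Wienhard \cite{GW18}.
\end{itemize}
Up to a sign character, which we suppress, such a representation is convex cocompact in $\Ha^{p,q-1}$ when $p$ is even and in $\Ha^{q,p-1}$ when $p$ is odd.

For a harmonic map $\sigma$ defined on a surface, let $\Osc_a(x)$ be the span of the derivatives of $\sigma$ of order at most $a$ at $x$. We adapt a term of Nie \cite{Nie24}. We call $\sigma$ \emph{alternating of depth $m$} if at every point there is an orthogonal splitting
\begin{equation}\label{eq:frenet}
\R^{k,l+1}=N_0\oplus N_1\oplus\dots\oplus N_m\oplus N_{m+1},\qquad \Osc_a=N_0\oplus\dots\oplus N_a\quad(0\le a\le m),
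\end{equation}
in which $N_1,\dots,N_m$ are planes, and $N_a$ is spacelike for odd $a$ and timelike for even $a$. The last summand may have any dimension, including zero. Unlike in the cyclic case, the curvature ellipses need not be circles.

\begin{mainthm}[Alternating Surfaces for Positive Representations]\label{thmC}
Let $\rho:\pi_1S\to\SO(p,q)$ be positive. For every Riemann surface structure $\Sigma$ on $S$, the harmonic map $\sigma:\tilde\Sigma\to\Omega_\rho$ is a proper spacelike embedding and is alternating of depth $p-1$.

Consequently, $\rho$ acts cocompactly on a properly embedded spacelike disk that has zero mean curvature, is alternating of depth $p-1$, and has the limit curve of $\rho$ as its boundary at infinity.
\end{mainthm}

For $(p,q)=(2,1)$, the first statement is the theorem of Schoen--Yau and Sampson on harmonic diffeomorphisms \cite{SY78,Sam78}. For $p=2$, the second is the existence theorem of Collier, Tholozan and Toulisse \cite{CTT19}. The first cases of rank three are the Hitchin representations into $\mathrm{PSL}(4,\R)\cong\SO_0(3,3)$ and $\SO_0(4,3)$, with surfaces in $\Ha^{3,2}$ and $\Ha^{4,2}$. The latter extend the $J$-holomorphic curves of $\Gtwosplit$-Hitchin representations to the whole $\SO_0(4,3)$-Hitchin component; see \S\ref{sec:cyclic}.

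\begin{mainthm}[Area Rigidity]\label{thmD}
Let $\rho:\pi_1S\to\SO(p,q)$ be positive. Then for every $\Sigma$,
\[\En_\rho(\Sigma)\ \ge\ \pi p(p-1)|\chi|,\]
with equality if and only if $\sigma$ is congruent to the Veronese embedding of the hyperbolic plane $\tilde\Sigma$ in $\Sym^{2p-2}\R^2$. The same bound holds for the area of the quotient of each minimal disk in Theorem \ref{thmC}.
\end{mainthm}

In rank at least three, we do not prove that the critical point of $\En_\rho$ is unique, and we do not build geometric structures from these surfaces. We leave both questions open.

\subsection{Techniques and Related Work}

\subsubsection{Principal eigenvalues}
Harmonic maps to round spheres arise by maximizing Laplace eigenvalues, an idea going back to Nadirashvili \cite{Nad96}; see \cite{KS24} for higher dimensions. Theorem \ref{thmA} has a similar origin. The operator is now the Laplacian of the flat bundle of $\rho$. It is not self-adjoint, but it has a Perron--Frobenius theory, and the harmonic map solves a \emph{minimization} problem over potentials (Proposition \ref{prop:comparison}). Our argument is modeled on the Donsker--Varadhan formula for principal eigenvalues \cite{DV75}, applied to a leafwise Laplacian as in \cite{Gar83}, although we need neither theory.

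\subsubsection{Persistence of the Frenet frame}
Theorem \ref{thmC} is proved by deforming $\rho$ to a Fuchsian representation. The main point is that the Frenet frame cannot degenerate along the way. This rests on an identity for the Gram determinants of the osculating spaces (Lemma \ref{lem:identities}). For cyclic surfaces the identity reduces to the Toda equations. In general it has one additional term, which has the favorable sign. For $m=1$, this is close to the classical continuity argument for the Jacobian of a harmonic map between surfaces.

\subsection{Organization}
\begin{itemize}
\item Section \ref{sec:prelim} collects what we need about convex cocompact and positive representations.
\item Section \ref{sec:harmonic} proves Theorem \ref{thmA}.
\item Section \ref{sec:conformal} proves Theorem \ref{thmB}.
\item Section \ref{sec:alternating} proves Theorems \ref{thmC} and \ref{thmD}, and compares our surfaces with the cyclic ones.
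\end{itemize}

\section{Preliminaries}\label{sec:prelim}

We set $\V=\R^{k,l+1}$ and $b=-\langle\cdot,\cdot\rangle$, so that $\Ha^{k,l}=\{b(v,v)=1\}$. We write $|\cdot|$ for the standard Euclidean norm and $\|\cdot\|$ for the operator norm. Note that $|v|\ge1$ on $\Ha^{k,l}$. The symbol $\asymp$ denotes equality up to bounded positive factors.

\subsection{Convex Cocompact Representations}

Let $\Gamma$ be a non-elementary hyperbolic group. Its action on $\del\Gamma$ is minimal. A representation $\rho:\Gamma\to\Or(k,l+1)$ is \emph{$P_1$-Anosov} if the ratio of the first two singular values of $\rho(\gamma)$ grows at least exponentially in the word length of $\gamma$. We use the following standard properties \cite{GW12,GGKW17,BPS19}.
\begin{itemize}
\item[(A1)] There is a continuous equivariant map $\xi$ from $\del\Gamma$ to the isotropic lines of $\V$, sending distinct points to non-orthogonal lines. It depends continuously on $\rho$.
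\item[(A2)] If $\gamma_j\to t$ and $\gamma_j^{-1}\to t'$ in $\del\Gamma$, then every accumulation point of $\rho(\gamma_j)/\|\rho(\gamma_j)\|$ has image $\xi(t)$ and kernel $\xi(t')^\perp$.
\end{itemize}

\begin{definition}\label{def:cc}
A $P_1$-Anosov representation is \textbf{convex cocompact} if $\xi$ lifts to a continuous map $\xi:\del\Gamma\to\{|v|=1\}$ such that $b(\xi(t),\xi(t'))>0$ for $t\ne t'$ and $\rho(\gamma)\xi(t)\in\R_{>0}\,\xi(\gamma t)$ for all $\gamma,t$.
\end{definition}

This is the characterization by negative limit sets from \cite{DGK18}, with a choice of lift from the projective group. Property (A2) becomes
\begin{equation}\label{eq:rankone}
\frac{\rho(\gamma_j)}{\|\rho(\gamma_j)\|}\longrightarrow b(\,\cdot\,,\xi(t'))\,\xi(t).
\end{equation}
A path of $P_1$-Anosov representations starting at a convex cocompact one stays convex cocompact. Indeed, the homotopy of limit maps lifts to the sphere, and none of the signs in Definition \ref{def:cc} can change. Along paths we always use this continuous lift.

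Let $C$ be the cone of finite sums $v=\sum c_i\xi(t_i)$ with $c_i\geq0$. If $T,T'\subset\del\Gamma$ are disjoint compact sets, then compactness gives $c>0$ such that
\begin{equation}\label{eq:twopoints}
b(v,\xi(t))+b(v,\xi(t'))\ \ge\ c\sum c_i\ \ge\ c|v|\qquad(v\in C,\ t\in T,\ t'\in T').
\end{equation}
Fix $v_0=\xi(t)+\xi(t')$ for some $t\ne t'$. Then $b(v,v_0)\asymp|v|$ on $C$. The cone $C$ is closed and contains no line, since it is generated by a compact subset of an open half-space. The \emph{convex hull of the limit set} is $\cC=C\cap\Ha^{k,l}$. We abbreviate $\Omega=\Omega_\rho$.

\begin{lemma}[Geometry of the Convex Hull]\label{lem:hull}
Let $\rho$ be convex cocompact.
\begin{enumerate}
\item Let $K\subset\Omega$ be compact. Then $|\rho(\gamma)v|\asymp\|\rho(\gamma)\|$ for $v\in K$ and $\gamma\in\Gamma$. If $\gamma_j\to t$, then $\rho(\gamma_j)v/|\rho(\gamma_j)v|\to\xi(t)$ uniformly on $K$.
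\item $\cC\subset\Omega$.
\item $\min_t b(v,\xi(t))\asymp|v|^{-1}$ for $v\in\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{eq:rankone} by passing to subsequences.

A nonzero vector $v\in C$ either is a multiple of some $\xi(t)$, or involves two distinct limit points. In the second case $b(v,v)>0$ and $b(v,\xi(t))>0$ for all $t$. This proves (2).

For (3), writing $v=\sum c_i\xi(t_i)$ gives $1=b(v,v)\ge|v|\min_tb(v,\xi(t))$. The reverse inequality uses that $\Gamma$ acts cocompactly on $\cC$. This is due to \cite{DGK18}, and we recall the reason.

Given $t$, take $\gamma_j$ along a geodesic ray to $t$. After extraction, $\gamma_j^{-1}$ and $\gamma_j^{-1}t$ have distinct limits, so \eqref{eq:rankone} gives $|\rho(\gamma_j)\xi(\gamma_j^{-1}t)|\to\infty$. Equivalently, $|\rho(\gamma_j)^{-1}\xi(t)|\to0$. Now consider the vectors of $\cC$ whose norm is at most twice the infimum over their orbit. If a sequence $v_j$ of them diverged, then $v_j/|v_j|$ would accumulate on a null vector of $C$, hence on some $\xi(t)$. An element $\gamma$ with $|\rho(\gamma)\xi(t)|<\frac12$ would then contradict the choice of $v_j$.

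Thus every $v\in\cC$ is $\rho(\gamma)v'$ with $v'$ in a fixed compact subset of $\Omega$. By (1),
\[b(v,\xi(t))=b(v',\rho(\gamma)^{-1}\xi(t))\ge c\,\|\rho(\gamma)\|^{-1}\ge c'|v|^{-1}.\qedhere\]
\end{proof}

\subsection{Positive Representations}

Let $m\geq1$. Equip $\Sym^{2m}\R^2$ with the form $b$ determined by $b(\ell^{2m},\ell'^{2m})=\det(\ell,\ell')^{2m}$, and let $\iota$ be the action of $\mathrm{PSL}(2,\R)$ on it. A \emph{model representation of depth $m$} is an orthogonal sum
\[(\iota\circ\rho_F)\oplus\alpha\quad\text{on}\quad\V=\Sym^{2m}\R^2\oplus\R^d,\]
where $\rho_F$ is Fuchsian, $(-1)^{m+1}b$ is positive definite on $\R^d$, and $\alpha:\pi_1S\to\Or(d)$. It is convex cocompact, with limit rays spanned by the powers $\ell^{2m}$. The form $(-1)^mb$ has signature $(m+1,m+d)$.

The following known results are all that we use about positivity.

\begin{theorem}\label{thm:known}
Let $\rho:\pi_1S\to\SO(p,q)$ be positive.
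\begin{enumerate}
\item After adding trivial summands so that $q\ge p+2$, and multiplying by a sign character, $\rho$ is joined to a model representation of depth $p-1$ by a path of $P_1$-Anosov representations.
\item The cross ratio of $\xi$ is positive: for $t\ne t'$, the function $b(\xi(\cdot),\xi(t))/b(\xi(\cdot),\xi(t'))$ is monotone on each of the two arcs of $\del\pi_1S$ from $t$ to $t'$.
\end{enumerate}
\end{theorem}

When $q=p$, the sign of the form is first chosen so that the principal block has signature $(p,p-1)$. Beyrer and Pozzetti \cite{BP21} proved (2), and proved that $\Theta$-positive representations are Anosov and form connected components. See \cite{Lab06} and \cite{BIW10,CTT19} for the Hitchin and maximal cases. For $q\geq p+2$, each of these components contains a model representation up to sign, by \cite{ABC19} when $p\ge3$ and by \cite{BGG06} when $p=2$. Adding trivial summands is what lets us include the exceptional components of $\SO(p,p+1)$.

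\begin{lemma}[The Veronese Surface]\label{lem:veronese}
Let $\rho$ be a model representation of depth $m$. There is a $\mathrm{PSL}(2,\R)$-equivariant harmonic map from the hyperbolic plane to $\cC$, and it is alternating of depth $m$.
\end{lemma}

\begin{proof}
Decompose $\Sym^{2m}\R^2=N_0\oplus\dots\oplus N_m$ under the rotations about the center $o$ of the disk, with $N_a$ of weight $\pm a$. The expansion $4^m\sin^{2m}\theta=\sum_{|a|\le m}(-1)^a\binom{2m}{m+a}e^{2ia\theta}$ shows that $b$ has sign $(-1)^a$ on $N_a$. The average of $\ell^{2m}$ over the unit circle lies in $C$ and spans $N_0$. Normalize it and let $\sigma$ be its orbit map.

The vector $\Delta\sigma(o)$ is rotation invariant, hence a multiple of $\sigma(o)$, so $\sigma$ is harmonic. The derivatives of the analytic map $\sigma$ at $o$ span $\Sym^{2m}\R^2$, by irreducibility. By harmonicity, mixed derivatives are combinations of pure derivatives of lower order. Since $\del_z^a\sigma(o)$ has weight $a$, it must be nonzero for $a\le m$. This gives \eqref{eq:frenet}, with $N_{m+1}=\R^d$.
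\end{proof}

\section{Harmonic Maps to \texorpdfstring{$\Ha^{k,l}$}{H(k,l)}}\label{sec:harmonic}

In this section we prove Theorem \ref{thmA} by a continuity method. The parameter is a smooth positive weight $w$ on $M$, so we write
\[\Delta=w^{-1}\dv(w\nabla\,\cdot\,),\qquad d\mu=w\,d\mathrm{vol}.\]
A \emph{section} is a $\rho$-equivariant map $\hM\to\V$, smooth unless stated otherwise. A \emph{solution} is a section $\sigma$ with values in $\Omega$ such that
\begin{equation}\label{eq:harmonic}
\Delta\sigma=P\sigma
\end{equation}
for some function $P$. Differentiating $b(\sigma,\sigma)=1$ twice gives $P=\langle d\sigma,d\sigma\rangle$. This is a function on $M$, of no particular sign. For $w=1$, the solutions are exactly the equivariant harmonic maps to $\Omega$.

\subsection{The Linear Theory}

Fix a solution $\sigma$ and put $L=\Delta-P$. If $u>0$ and $Lu=0$ on $\hM$, then for every function $f$,
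\begin{equation}\label{eq:quotient}
\cL_u\Big(\frac fu\Big)=\frac{Lf}{u},\qquad\text{where}\quad\cL_u=\Delta+2\nabla\log u\cdot\nabla=\frac1{wu^2}\dv(wu^2\nabla\,\cdot\,).
\end{equation}
The operator $\cL_u$ has no term of order zero, so it obeys the strong maximum principle. We apply this to the positive functions
\[u_t=b(\sigma,\xi(t)),\qquad h=b(\sigma,v_0).\]
Let $\mathcal F$ be the space of continuous $\Gamma$-invariant functions on $\hM\times\del\Gamma$ that are smooth in the first variable. Let $\cL$ act on $\mathcal F$ as $\cL_{u_t}$ on each leaf $\hM\times\{t\}$. A section $\tau$ defines an element $[\tau]=b(\tau,\xi(t))/u_t$ of $\mathcal F$, and
\[\cL[\tau]=[L\tau],\qquad[f\sigma]=f\quad\text{for }f\in C^\infty(M).\]

\begin{lemma}[Leafwise Maximum Principle]\label{lem:liouville}
If $F\in\mathcal F$ and $\cL F\ge0$, then $F$ is constant.
\end{lemma}

\begin{proof}
By cocompactness, $F$ attains its maximum. It is then constant on the leaf through that point. The translates of this leaf are dense, by minimality.
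\end{proof}

\begin{lemma}[Kernel and Image]\label{lem:linear}
Let $\sigma$ be a solution.
\begin{enumerate}
\item The map $\sigma$ is proper and takes values in $\cC$, and $\sigma(x)/|\sigma(x)|\to\xi(t)$ as $x\to t\in\del\Gamma$.
\item The kernel of $L$ on sections is $\R\sigma$.
\item A section $\eta$ is in the image of $L$ if and only if $\int_Mb(\eta,\sigma)\,d\mu=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Properness and the boundary behavior follow from Lemma \ref{lem:hull}(1). Let $\phi$ be a linear form that is non-negative on $C$. The function $\phi(\sigma)/h$ is annihilated by $\cL_h$, and its limits at infinity are $\phi(\xi(t))/b(\xi(t),v_0)\ge0$. Hence it is non-negative. Since $C$ is closed and convex, $\sigma$ takes values in $C$. In particular $h\asymp|\sigma|$.

(2) Suppose $L\tau=0$. By Lemma \ref{lem:liouville}, $[\tau]$ is constant. Subtracting a multiple of $\sigma$, we may assume that $\tau$ is orthogonal to every $\xi(t)$. For $x$ in a compact set, \eqref{eq:rankone} then gives $|\tau(\gamma x)|=o(\|\rho(\gamma)\|)$, whereas $h(\gamma x)\asymp\|\rho(\gamma)\|$. So $\tau/h$ tends to zero at infinity. Its coordinates are annihilated by $\cL_h$, hence $\tau=0$.

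(3) The operator $L$ is elliptic, and it is symmetric for the non-degenerate pairing $\int_Mb(\cdot,\cdot)\,d\mu$. Apply the Fredholm alternative and (2).
\end{proof}

\subsection{Uniqueness and Non-degeneracy}

The next result replaces the minimizing property of harmonic maps to non-positively curved targets.

\begin{proposition}[Comparison of Potentials]\label{prop:comparison}
Let $\sigma$ be a solution with potential $P$. Let $\sigma'$ be a section and $P'\in C^\infty(M)$. Suppose that the functions $u'_t=b(\sigma',\xi(t))$ are positive and satisfy $\Delta u'_t\le P'u'_t$. Then
\[\int_MP\,d\mu\le\int_MP'\,d\mu,\]
with equality only if $P=P'$. In particular, each weight has at most one solution.
\end{proposition}

\begin{proof}
Let $F=\log(u_t/u'_t)\in\mathcal F$. Applying \eqref{eq:quotient} to $u'_t/u_t=e^{-F}$ gives
\[\cL F=P-\frac{\Delta u'_t}{u'_t}+|\nabla F|^2\ \ge\ P-P'+|\nabla F|^2.\]
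Let $c$ be the $\mu$-average of $P-P'$. Since $b(\sigma,\sigma)=1$, Lemma \ref{lem:linear}(3) provides a section $\tau$ with $L\tau=(P-P'-c)\sigma$. Then
\[\cL(F-[\tau])\ge c+|\nabla F|^2.\]
Suppose $c\ge0$. By Lemma \ref{lem:liouville}, $F-[\tau]$ is constant, so $c=0$ and $\nabla F=0$. Therefore $P-P'=\cL[\tau]=\cL F=0$.

If $\sigma'$ is a second solution, then the inequality holds in both directions, so $P=P'$. By Lemma \ref{lem:linear}(2), $\sigma'$ is a multiple of $\sigma$. Both take values in $\Omega$, so they are equal.
\end{proof}

The linearization of \eqref{eq:harmonic} at $\sigma$ is the \emph{Jacobi operator} $J\tau=L\tau-b(L\tau,\sigma)\sigma$, acting on sections of $\sigma^\perp$.

\begin{proposition}[No Jacobi Fields]\label{prop:jacobi}
The operator $J:C^{2,\alpha}(\sigma^\perp)\to C^{0,\alpha}(\sigma^\perp)$ is invertible.
\end{proposition}

\begin{proof}
Since $J$ has the symbol of a scalar Laplacian, it has index zero, and its kernel consists of smooth sections. Suppose that $b(\tau,\sigma)=0$ and $L\tau=f\sigma$ with $f\in C^\infty(M)$. Then $F=[\tau]$ satisfies $\cL F=f$. The section $f\tau$ is orthogonal to $\sigma$, so $f\tau=L\eta$ for some section $\eta$. Therefore
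\[\cL\big(\tfrac12F^2-[\eta]\big)=fF+|\nabla F|^2-fF=|\nabla F|^2.\]
Lemma \ref{lem:liouville} gives $\nabla F=0$, hence $f=0$. By Lemma \ref{lem:linear}(2), $\tau$ is a multiple of $\sigma$, so $\tau=0$.
\end{proof}

\subsection{The A Priori Estimate}

Let $\mathbf W$ be the span of $C$. Using a partition of unity, fix a section $\sigma_\star$ with values in the interior of $C$ in $\mathbf W$. Note that $b(\sigma_\star,\xi(t))>0$ for all $t$.

\begin{proposition}[Compactness]\label{prop:apriori}
Let $w$ range over a family of weights that is bounded in $C^\infty(M)$ and bounded away from zero. Then the corresponding solutions are bounded in $C^\infty_{\mathrm{loc}}(\hM,\V)$.
\end{proposition}

\begin{proof}
\textbf{Step 0: Setup.} Let $\sigma$ be a solution. The letter $A$ denotes constants that may depend on a compact subset of $\hM$, but not on $w$ or $\sigma$. For a non-empty compact set $T\subset\del\Gamma$, put
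\[u_T=\min_{t\in T}u_t.\]
This function is positive and locally Lipschitz. It satisfies $Lu_T\le0$ weakly, since this holds for minima over finite subsets of $T$ and passes to the limit.

\medskip
\textbf{Step 1: Bound the energy.} Apply Proposition \ref{prop:comparison} to $\sigma'=\sigma_\star$. The function $\Delta u'_t/u'_t$ is continuous and $\Gamma$-invariant, so it is bounded by a constant $P'$, uniformly in $w$. Hence $\int_MP\,d\mu\le A$.

\medskip
\textbf{Step 2: Bound $\nabla\log u_T$ in $L^2$.} Given a compact set in $\hM$, choose $\psi\in C_c^\infty(\hM)$ that is positive on it and satisfies $\sum_\gamma\psi^2\circ\gamma=1$. Testing $Lu_T\le0$ against $\psi^2/u_T$ gives
\[\int\psi^2|\nabla\log u_T|^2d\mu\le\int\psi^2P\,d\mu+2\int\psi\,\nabla\psi\cdot\nabla\log u_T\,d\mu.\]
The first term on the right equals $\int_MP\,d\mu$, whatever the sign of $P$. By Step 1 and the Cauchy--Schwarz inequality, $\nabla\log u_T$ is bounded in $L^2$ on compact sets.

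\medskip
\textbf{Step 3: Bound $\log|\sigma|$ in $L^2$.} No point of $\del\Gamma$ is fixed by all of $\Gamma$. We can therefore cover $\del\Gamma$ by finitely many compact sets $T_i$ and choose $\gamma_i\in\Gamma$ with $\gamma_iT_i\cap T_i=\emptyset$. By equivariance and \eqref{eq:twopoints},
\[u_{T_i}(x)+u_{T_i}(\gamma_i^{-1}x)\ge A^{-1}|\sigma(x)|\qquad\text{for all }i.\]
By Lemma \ref{lem:hull}(3), for each $x$ there is an index $i$ with $u_{T_i}(x)\le A|\sigma(x)|^{-1}$. Dividing, we obtain
\[0\le2\log|\sigma(x)|\le A+\sum_i\big|\log u_{T_i}(\gamma_i^{-1}x)-\log u_{T_i}(x)\big|.\]
Let $K\subset\hM$ be compact, and apply the Poincar\'e inequality on a bounded connected smooth domain containing $K$ and every $\gamma_i^{-1}K$. By Step 2, the right side is bounded in $L^2(K)$.

\medskip
\textbf{Step 4: Bound $\sigma$ pointwise.} Let $y=u_{\del\Gamma}/h$. By \eqref{eq:quotient}, $\dv(wh^2\nabla y)\le0$ weakly. Equivalently, $F=-\log y$ satisfies
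\[\dv\big(wh^2y\,\nabla F\big)\ge0.\]
Lemma \ref{lem:hull}(3) says that $h^2y\asymp1$. This inequality is therefore uniformly elliptic, and $F=2\log|\sigma|+O(1)$. The local boundedness theorem for subsolutions \cite[Theorem 8.17]{GT} and Step 3 now bound $\sigma$ on compact sets.

\medskip
\textbf{Step 5: Bootstrap.} The bounded map $Y=\sigma/h$ satisfies
\[\dv(wh^2\nabla Y)=0,\qquad h^{-2}=b(Y,Y).\]
By Step 4, $h$ is locally bounded above and away from zero. The De Giorgi--Nash theorem \cite[Theorem 8.24]{GT} bounds $Y$ in $C^{0,\alpha}_{\mathrm{loc}}$, and hence also $h$. Schauder estimates, starting with \cite[Theorem 8.32]{GT}, then bound all derivatives of $Y$, $h$ and $\sigma=hY$.
\end{proof}

\subsection{Existence}

The continuity method starts from a Perron--Frobenius eigensection.

\begin{lemma}[A First Solution]\label{lem:start}
There is a weight $w_0$ that admits a solution.
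\end{lemma}

\begin{proof}
In this proof $\Delta$ is unweighted. Consider the Banach space of $C^{0,\alpha}$ sections with values in $\mathbf W$, and let $\mathcal P$ be the cone of those with values in $C$. It is closed, contains no line, and has $\sigma_\star$ in its interior. Choose $\kappa>0$ so large that $(\kappa-\Delta)\sigma_\star$ is also in the interior.

We claim that $(\kappa-\Delta)\tau\in\mathcal P$ implies $\tau\in\mathcal P$, for $\mathbf W$-valued sections $\tau$ of class $C^{2,\alpha}$. Otherwise, take the least $c>0$ with $\tau+c\sigma_\star\in\mathcal P$. There is then a nonzero linear form $\phi$ on $\mathbf W$, non-negative on $C$, such that $f=\phi(\tau+c\sigma_\star)\ge0$ vanishes somewhere. At that point $(\kappa-\Delta)f\le0$, which contradicts the choice of $\kappa$.

Thus $\kappa-\Delta$ is injective, hence invertible, and its inverse $R$ is a compact operator preserving $\mathcal P$. For large $\kappa'$ we have $\kappa'\sigma_\star-(\kappa-\Delta)\sigma_\star\in\mathcal P$, so $\kappa'R\sigma_\star-\sigma_\star\in\mathcal P$. Hence the spectral radius of $R$ is at least $1/\kappa'$. The Krein--Rutman theorem gives a nonzero $\tau\in\mathcal P$, necessarily smooth, with $\Delta\tau=\lambda\tau$ for some $\lambda\in\R$.

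Each function $b(\tau,\xi(t))\ge0$ is positive or identically zero, by the strong maximum principle. If one vanished, all would vanish by minimality, and then $b(\tau,v_0)=0$, so $\tau=0$. Thus all are positive, and so is $w_0=b(\tau,\tau)$. The section $\sigma=\tau/\sqrt{w_0}$ takes values in $\Omega$, and
\[\dv(w_0\nabla\sigma)=\sqrt{w_0}\,\Delta\tau-\tau\,\Delta\sqrt{w_0}\]
is a multiple of $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $I$ be the set of $s\in[0,1]$ for which the weight $(1-s)w_0+s$ admits a solution. It contains $0$. It is open by Proposition \ref{prop:jacobi} and the implicit function theorem, since $\Omega$ is open and $M$ is compact. It is closed by Proposition \ref{prop:apriori}, since limits of solutions take values in the closed set $\cC\subset\Omega$. Hence $1\in I$. Proposition \ref{prop:comparison} gives uniqueness, and Lemma \ref{lem:linear}(1) gives the statements about properness and the image.

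For the dependence on parameters, note that the flat bundles of nearby representations on a path can be identified, preserving $b$, so that their connections vary continuously in $C^\infty$. The implicit function theorem gives harmonic maps for nearby metrics and representations, with the stated regularity. By (A1) they take values in the corresponding sets $\Omega_\rho$, so they are the unique ones.
\end{proof}

\section{Conformal Harmonic Maps}\label{sec:conformal}

In this section $M=S$, $\Gamma=\pi_1S$ and $w=1$. The harmonic map and its energy $\En_\rho=\frac12\int_SP\,dA$ depend only on the conformal class of the metric. We prove properness following Schoen--Yau and Sacks--Uhlenbeck \cite{SY79,SU82}. Their estimate on annuli needs a new proof, because $P$ may be negative.

Let $\ell(\gamma)$ be the logarithm of the spectral radius of $\rho(\gamma)$. By the Anosov property, $\ell(\gamma)>0$ for $\gamma\ne1$, and only finitely many conjugacy classes have $\ell$ below a given bound.

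\begin{lemma}[Energy of Annuli]\label{lem:annulus}
Let $\sigma$ be the harmonic map for a metric on $S$.
\begin{enumerate}
\item Every Lipschitz function $\psi$ on $S$ satisfies $\int_S(|\nabla\psi|^2+P\psi^2)\,dA\ge0$. In particular $\En_\rho\ge0$.
\item If $S$ contains an embedded annulus conformal to $(0,H)\times\R/\Z$, with core curve $\gamma\ne1$, then
\[2\En_\rho\ge\frac H2\,\ell(\gamma)^2-\frac{\pi^2}H.\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\psi_0>0$ be the first eigenfunction of $-\Delta+P$ on $S$. If its eigenvalue were negative, then $\cL_h(\psi_0/h)>0$ on $\tilde S$. This is impossible, because $\psi_0/h$ is positive and tends to zero at infinity.

(2) Let $(x,y)$ be the coordinates on the annulus. Put $\psi_1=\sin(\pi x/H)$ there and $\psi_1=0$ elsewhere, and let $\psi_2=(1-\psi_1^2)^{1/2}$. Then $\int_S(|\nabla\psi_1|^2+|\nabla\psi_2|^2)\,dA=\pi^2/H$.

Let $t$ be the attracting point of $\gamma$. The closed form $\theta=d\log u_t$ descends to the annulus, where it has period $\pm\ell(\gamma)$ and satisfies $P=\dv\theta+|\theta|^2$. Integrating by parts,
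\[\int_S(|\nabla\psi_1|^2+P\psi_1^2)\,dA=\int|d\psi_1-\psi_1\theta|^2dA\ge\int\psi_1^2\,\theta(\del_y)^2\,dx\,dy\ge\frac H2\,\ell(\gamma)^2.\]
Now add inequality (1) for $\psi_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Smoothness follows from Theorem \ref{thmA}. Let $g_j$ be hyperbolic metrics with bounded energy. By Lemma \ref{lem:annulus} and the collar lemma, their systoles are bounded below. By Mumford's theorem, after extraction there are diffeomorphisms $\varphi_j$ such that $\varphi_j^*g_j$ converges.

Fix a finite filling system of simple closed curves $\gamma_i$. There is $H>0$ such that each $\varphi_j(\gamma_i)$ is the core of an annulus of modulus $H$ for $g_j$. By Lemma \ref{lem:annulus}, the numbers $\ell(\varphi_j(\gamma_i))$ are bounded. Hence the $\varphi_j$ lie in finitely many mapping classes, and a subsequence of $g_j$ converges in $T(S)$. This proves properness.

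Finally, $\sigma$ is a critical point of the energy among equivariant maps. The derivative of $\En_\rho$ along a variation $\dot g$ of the metric may therefore be computed with $\sigma$ fixed. It equals
\[-\frac12\int_S\big(\dot g,\ \sigma^*\langle\cdot,\cdot\rangle-\tfrac12Pg\big)_g\,dA.\]
At a critical point this vanishes for all $\dot g$, so $\sigma^*\langle\cdot,\cdot\rangle=\frac12Pg$.
\end{proof}

\section{Alternating Surfaces}\label{sec:alternating}

In this section we prove Theorems \ref{thmC} and \ref{thmD}. Fix a Riemann surface $\Sigma$ on $S$, with canonical bundle $\K$ and hyperbolic metric $\lambda^2|dz|^2$. We write $\del,\delbar$ for the derivatives in a local coordinate $z=x+iy$, and extend $b$ complex bilinearly.

\subsection{The Frenet Equations}

Let $\sigma:\tilde\Sigma\to\Ha^{k,l}$ be an equivariant harmonic map. Then $\del\delbar\sigma=e\,\sigma$, where $e=\lambda^2P/4$. For $i\ge0$, put $\sigma_i=\del^i\sigma$ and $\sigma_{-i}=\overline{\sigma_i}$. We have
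\begin{equation}\label{eq:lowering}
\delbar\sigma_{i+1}=\del^i(e\sigma)\in e\,\sigma_i+\mathrm{span}(\sigma_0,\dots,\sigma_{i-1})\qquad(i\ge0),
\end{equation}
so $\Osc_a\otimes\C$ is spanned by $\sigma_{-a},\dots,\sigma_a$. Let $D_a$ be the absolute value of their Gram determinant for $b$. This determinant is real, and a change of coordinate acts on the $\sigma_i$ by a triangular matrix. It follows that
\[d_a=D_a^{1/2}\lambda^{-a(a+1)}\]
is a continuous function on $S$. It is positive exactly where $\Osc_a$ is non-degenerate of dimension $2a+1$.

Suppose now that $\sigma$ is alternating of depth $m$. For $v\in N_a\otimes\C$, write $\|v\|^2=(-1)^ab(v,\bar v)\ge0$. We use the following objects, with $n_0=\eta_0=\sigma$.
\begin{itemize}
\item For $1\le a\le m+1$, $n_a\in N_a\otimes\C$ is the component of $\sigma_a$ orthogonal to $\Osc_{a-1}$. It is a vector-valued $a$-differential, and $(n_a,\bar n_a)$ is a basis of $N_a\otimes\C$ when $a\le m$.
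\item For $1\le a\le m$, $\eta_a\in N_a\otimes\C$ is defined by $b(\eta_a,n_a)=1$ and $b(\eta_a,\bar n_a)=0$. Thus $b(\cdot,\eta_a)$ reads off the coefficient of $\sigma_a$ in the basis $\sigma_{-a},\dots,\sigma_a$.
\item For $1\le a\le m$, we set $\delta_a=(D_a/D_{a-1})^{1/2}$ and $\kappa_a=b(\sigma_{a+1},\bar\eta_a)$.
\end{itemize}
By the conjugate of \eqref{eq:lowering}, $\sigma_a$ is the only vector among $\sigma_{-a},\dots,\sigma_a$ whose $\del$-derivative can leave $\Osc_a\otimes\C$. Hence every local section $v$ of $N_a\otimes\C$, with $1\le a\le m$, satisfies
\begin{equation}\label{eq:structure}
\begin{aligned}
\del v&\equiv b(v,\eta_a)\,n_{a+1}-b(v,n_a)\,\eta_{a-1},\\
\delbar v&\equiv b(v,\bar\eta_a)\,\bar n_{a+1}-b(v,\bar n_a)\,\bar\eta_{a-1}
\end{aligned}\qquad\bmod N_a\otimes\C.
\end{equation}
The terms in $N_{a-1}$ are found by differentiating $b(v,\sigma_i)=0$ for $|i|<a$.

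\begin{lemma}[Two Identities]\label{lem:identities}
If $\sigma$ is alternating of depth $m$, then for $1\le a\le m$,
\begin{gather}
\tfrac12\del\delbar\log D_a=e-|\kappa_a|^2-\|\eta_a\|^2\|n_{a+1}\|^2,\label{eq:gram}\\
\int_S\Big(\delta_a\|\eta_{a-1}\|^2-\frac{\|n_{a+1}\|^2}{\delta_a}\Big)dx\,dy=\pi a|\chi|.\label{eq:degree}
\end{gather}
In particular, the hyperbolic Laplacian satisfies
\begin{equation}\label{eq:super}
\Delta\log d_a\le P-a(a+1).
\end{equation}
\end{lemma}

\begin{proof}
Write
\begin{equation}\label{eq:expansion}
\sigma_{a+1}=\sum_{|i|\le a}c_i\sigma_i+n_{a+1},\qquad\text{so that }c_{-a}=\kappa_a.
\end{equation}
Consider the matrix of $\del$ followed by projection to $\Osc_a\otimes\C$, in the basis $(\sigma_i)$. Its only possibly nonzero diagonal entry is $c_a$. Hence $\del\log D_a=2c_a$.

Apply $\delbar$ to \eqref{eq:expansion} and pair with $\eta_a$. The left side gives $e$, by \eqref{eq:lowering}. On the right, $b(\delbar\sigma_i,\eta_a)$ vanishes for $-a<i\le a$ and equals $\bar\kappa_a$ for $i=-a$. By \eqref{eq:structure} and the alternation of signs,
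\[b(\delbar n_{a+1},\eta_a)=-b(n_{a+1},\delbar\eta_a)=-b(\eta_a,\bar\eta_a)\,b(n_{a+1},\bar n_{a+1})=\|\eta_a\|^2\|n_{a+1}\|^2.\]
Therefore $e=\delbar c_a+|\kappa_a|^2+\|\eta_a\|^2\|n_{a+1}\|^2$, which is \eqref{eq:gram}. Since $\del\delbar\log\lambda=\lambda^2/4$, we obtain \eqref{eq:super}.

For \eqref{eq:degree}, choose a local isotropic section $\epsilon$ of $N_a\otimes\C$ with $\|\epsilon\|=1$, and write $n_a=\alpha\epsilon+\beta\bar\epsilon$. The Gram determinant of $(n_a,\bar n_a)$ is $-(|\alpha|^2-|\beta|^2)^2$. After exchanging $\epsilon$ and $\bar\epsilon$ if necessary, $|\alpha|^2-|\beta|^2=\delta_a>0$. This condition selects a line bundle $\C\epsilon$ on $S$. Since $\alpha\epsilon\,dz^a$ is a nowhere vanishing section of $\C\epsilon\otimes\K^a$, the degree of $\C\epsilon$ is $-a|\chi|$.

Let $H(v)=(-1)^ab(v,\bar v)$, a parallel Hermitian form. The Chern--Weil formula for the projected connection on $\C\epsilon$ reads
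\[\pi a|\chi|=\int_S\big(H(\del\epsilon)-H(\delbar\epsilon)\big)\,dx\,dy.\]
The $\bar\epsilon$-components of $\del\epsilon$ and $\delbar\epsilon$ vanish, and their $\epsilon$-components have equal modulus. The remaining components are given by \eqref{eq:structure}. From $\epsilon=(\bar\alpha n_a-\beta\bar n_a)/\delta_a$ we get
\[|b(\epsilon,\eta_a)|=\frac{|\alpha|}{\delta_a},\quad|b(\epsilon,\bar\eta_a)|=\frac{|\beta|}{\delta_a},\quad|b(\epsilon,n_a)|=|\beta|,\quad|b(\epsilon,\bar n_a)|=|\alpha|.\]
As $H=-\|\cdot\|^2$ on $N_{a\pm1}\otimes\C$, the integrand is the one in \eqref{eq:degree}.
\end{proof}

\subsection{Persistence of the Frenet Frame}

In a limit of alternating maps, inequality \eqref{eq:super} forces $d_a$ to vanish either nowhere or everywhere. The degree formula \eqref{eq:degree} excludes the second case.

\begin{theorem}[Persistence]\label{thm:persistence}
Let $(\rho_s)_{s\in[0,1]}$ be a path of convex cocompact representations of $\pi_1S$, with harmonic maps $\sigma^s$ on $\tilde\Sigma$. If $\sigma^0$ is alternating of depth $m$, then so is every $\sigma^s$.
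\end{theorem}

\begin{proof}
By Theorem \ref{thmA}, $\sigma^s$ varies continuously in $C^\infty_{\mathrm{loc}}$. The signature of $\Osc_a$ is locally constant where $d_a>0$. So the set of $s$ for which $\sigma^s$ is alternating of depth $m$ is open. To see that it is closed, let $s_j\to s$ with $s_j$ in this set. It suffices to show that $d^s_a>0$ everywhere for $a\le m$. We argue by induction on $a$, starting from $d_0=1$.

Let $f_j=\log d_a^{s_j}$, with average $\bar f_j$. By \eqref{eq:super}, $\Delta f_j$ is bounded above uniformly in $j$. The Green's function of $S$ is bounded below, so there is a constant $A$ with
\[f_j\ge\bar f_j-A.\]
Suppose that $d_a^s$ vanishes at some point. Then $\bar f_j\to-\infty$. The non-negative functions $f_j-\bar f_j+A$ have average $A$, so $f_j\to-\infty$ in measure. Since $d_a^{s_j}\to d_a^s$ uniformly, we conclude that $d_a^s\equiv0$.

By the induction hypothesis $d^s_{a-1}>0$. Hence, measured in the hyperbolic metric, $\|\eta_{a-1}\|$ stays bounded along the sequence and $\delta_a\to0$ uniformly. But \eqref{eq:degree} gives $\int_S\delta_a\|\eta_{a-1}\|^2dx\,dy\ge\pi a|\chi|$ for every $j$. This is a contradiction.
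\end{proof}

\subsection{Embeddedness}

Injectivity follows from the level set argument of Rad\'o, Kneser and Choquet, applied to the ratios $u_t/u_{t'}$.

\begin{proposition}[Injectivity]\label{prop:injective}
If $\rho$ is positive, then $\sigma$ is injective.
\end{proposition}

\begin{proof}
For $t\ne t'$, let $R=u_t/u_{t'}$, so that $\cL_{u_{t'}}R=0$. By Lemma \ref{lem:linear}(1), $R$ extends to a continuous map from the closed disk $\tilde\Sigma\cup\del\pi_1S$ to $[0,\infty]$. Its boundary values are the function in Theorem \ref{thm:known}(2).

Fix $c\in(0,\infty)$. Each of the sets $\{R>c\}$ and $\{R<c\}$ meets the boundary circle in an interval. By the maximum principle, each of their components meets the circle. Both sets are therefore connected, and so are their intersections with $\tilde\Sigma$.

Near a critical point on the level $c$, we would have $R-c=\mathrm{Re}(\zeta z^r)+o(|z|^r)$ with $\zeta\ne0$ and $r\ge2$ \cite{HW53}. The signs would alternate on at least four sectors, which contradicts the connectedness of both sets, by the Jordan curve theorem. So the level set is a smooth curve. It has no closed component, by the maximum principle, and its complement has two components. Hence it is a single properly embedded line. We orient it so that $\{R>c\}$ lies to its left.

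Suppose that $\sigma(x)=\sigma(x')$ with $x\ne x'$. For every pair $(t,t')$, the points $x$ and $x'$ lie on the same oriented level line of $u_t/u_{t'}$. The order in which they appear is locally constant in $(t,t')$, because regular level arcs vary continuously. The space of ordered pairs of distinct points on a circle is connected, so this order is constant. But exchanging $t$ and $t'$ reverses it, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Adding trivial summands does not change the harmonic map, by uniqueness. If this map is alternating in the larger space, then it is alternating in the original one, since only $N_{m+1}$ changes. By Theorem \ref{thm:known}(1), we may thus join $\rho$ to a model representation of depth $m=p-1$ through convex cocompact representations. Since $T(S)$ is connected, we may also assume that the Fuchsian factor of the model is the holonomy of the hyperbolic metric of $\Sigma$.

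The harmonic map of the model is then the Veronese surface of Lemma \ref{lem:veronese}. By Theorem \ref{thm:persistence}, $\sigma$ is alternating of depth $m$. In particular $d\sigma$ maps onto the spacelike plane $N_1$, so $\sigma$ is a spacelike immersion. It is injective by Proposition \ref{prop:injective}. By Lemma \ref{lem:linear}(1), it is proper and its boundary at infinity is the limit curve.

For the last statement, take $\Sigma$ to be a minimum of $\En_\rho$. By Theorem \ref{thmB}, $\sigma$ is then a conformal harmonic immersion, so its mean curvature vanishes.
\end{proof}

\subsection{Area Rigidity}

\begin{proof}[Proof of Theorem \ref{thmD}]
Let $m=p-1$. Integrating \eqref{eq:super} with $a=m$ gives $2\En_\rho\ge m(m+1)\cdot2\pi|\chi|$, which is the inequality. For a conformal spacelike immersion the energy equals the area.

By \eqref{eq:gram}, equality holds if and only if $\kappa_m=0$ and $n_{m+1}=0$. This is the case for the Veronese surface, by rotational symmetry. Conversely, assume that equality holds. The proof of Lemma \ref{lem:identities} shows that the projection of $\delbar\eta_a$ to $\Osc_a\otimes\C$ is $-\bar\kappa_a\bar\eta_a$. By \eqref{eq:expansion}, the component of $\delbar n_{a+1}$ orthogonal to $\Osc_a$ is $-\kappa_a\bar n_{a+1}$. Hence
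\[\delbar\, b(\eta_a,\eta_a)=-2\bar\kappa_a\,b(\eta_a,\bar\eta_a),\qquad\delbar\, b(n_{a+1},n_{a+1})=-2\kappa_a\,b(n_{a+1},\bar n_{a+1}).\]
If $\kappa_a=0$, then $b(\eta_a,\eta_a)$ is a holomorphic section of $\K^{-2a}$, so it vanishes. Then $n_a$ is isotropic too, and the second formula gives $\kappa_{a-1}=0$ when $a\ge2$. By descending induction, all $\kappa_a$ vanish and all $n_a$ are isotropic.

It follows that $\delta_a=\|n_a\|^2=\|\eta_a\|^{-2}$ and $e=\delta_1$. With $\delta_0=1$ and $\delta_{m+1}=0$, equations \eqref{eq:structure} and \eqref{eq:gram} give, for $1\le a\le m$,
\[\del n_a=n_{a+1}+(\del\log\delta_a)\,n_a,\qquad\delbar n_a=\frac{\delta_a}{\delta_{a-1}}\,n_{a-1},\qquad\del\delbar\log\delta_a=\frac{\delta_a}{\delta_{a-1}}-\frac{\delta_{a+1}}{\delta_a}.\]
The Veronese surface gives another solution $(\delta'_a)$ of the last system. Suppose that the maximum of $\delta_a/\delta'_a$ over $S$ and $0\le a\le m$ exceeds $1$, and take the least $a$ for which it is attained. At a maximum point the system gives $\del\delbar\log(\delta_a/\delta'_a)>0$, which is impossible. By symmetry, $\delta_a=\delta'_a$ for all $a$. The two Frenet frames then have the same Gram matrix and solve the same linear system, so the two maps are congruent.
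\end{proof}

\begin{remark}
Let $g$ be any Riemannian metric on $S$, and let $\lambda(g,\rho)$ be the eigenvalue of the twisted Laplacian found in Lemma \ref{lem:start}. For positive $\rho$, Proposition \ref{prop:comparison} and Theorem \ref{thmD} give the sharp spectral bound
\[\lambda(g,\rho)\,\mathrm{Area}(S,g)\ge2\pi p(p-1)|\chi|.\]
\end{remark}

\subsection{The Cyclic Case: Comparison with Higgs Bundles}\label{sec:cyclic}

We finish by checking that Theorem \ref{thmA} recovers the surfaces of cyclic Hitchin representations.

\begin{proposition}[Continuation]
Let $(\rho_s)$ be a path of convex cocompact representations, and $\nu_s:\tilde\Sigma\to\Ha^{k,l}$ a continuous family of $\rho_s$-equivariant harmonic maps. If $\nu_0$ takes values in $\Omega_{\rho_0}$, then every $\nu_s$ is the map of Theorem \ref{thmA}.
\end{proposition}

\begin{proof}
The set of $s$ for which $\nu_s$ takes values in $\Omega_{\rho_s}$ is open. By uniqueness it is the set where $\nu_s=\sigma^s$, which is closed.
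\end{proof}

Consider a cyclic Higgs bundle in the Hitchin section of $\SO(p,p-1)$, with top differential $q_{2p-2}$. The unit section of its trivial summand is an equivariant harmonic map \cite{Bar10,Nie24}. Scaling $q_{2p-2}$ to zero joins this map, up to sign, to the Veronese surface through Hitchin representations. It is therefore the map of Theorem \ref{thmA}. For $p=4$, these maps are the $J$-holomorphic curves from which Davalo and Evans build the $\mathsf{Ein}^{2,3}$-structures of $\Gtwosplit$-Hitchin representations \cite{DE25}.

\end{document}
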